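\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\Div}{\mathop{\rm div}\nolimits}
\newcommand{\Curl}{\mathop{\rm curl}\nolimits}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}
\title{Two-component minimizers of smooth uniformly convex functionals that are not Lipschitz}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a minimizer $u\colon B\subset\R^3\to\R^2$ of a functional $\int F(\nabla u)$, where $F$ is smooth and uniformly convex and has bounded second derivatives, need not be Lipschitz: its gradient can blow up like a power of the distance to a point. Neither of the two dimensions can be lowered. We also prove that if the number of independent variables is large, then a minimizer with two components can be unbounded.
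\end{abstract}

\section{Introduction}
\label{sec:intro}

In 1957 and 1958, De Giorgi and Nash completed the solution of Hilbert's nineteenth problem by showing that scalar minimizers of regular variational integrals are smooth, see [\ref{bib:DeG1},\ref{bib:Nash}]. For vector valued functions of two variables smoothness had been established earlier by Morrey, see [\ref{bib:Mor}]. The setting of these results is the following, where $B$ denotes the unit ball of $\R^n.$

\begin{Definition}
\label{def:regular}
A function $F\colon\R^{m\times n}\to\R$ is called a regular integrand if it is of class $C^\infty$ and $cI\leq D^2F\leq CI$ everywhere, for some constants $0<c\leq C.$ A map $u\in W^{1,2}(B,\R^m)$ is called a minimizer for $F$ if
$$\int_BF(\nabla u)\ud x\leq\int_BF(\nabla u+\nabla\varphi)\ud x\quad\text{for all}\quad\varphi\in W_0^{1,2}(B,\R^m).$$
\end{Definition}

When $n\geq3$ and $m\geq2,$ minimizers still lie in $W^{2,2}_{\rm loc},$ and they are H\"older continuous if $n\leq4$ [\ref{bib:Cam}], but they may have singularities. After De Giorgi's example of an unbounded solution of a linear system with measurable coefficients [\ref{bib:DeG2}], Ne\v{c}as [\ref{bib:Nec}] found a singular minimizer for a regular integrand, with $n$ large and $m=n^2.$ Hao, Leonardi and Ne\v{c}as [\ref{bib:HLN}] reached $n=5,$ and \v{S}ver\'ak and Yan [\ref{bib:SY1}] reached $n=3,$ $m=5.$ Finally Mooney and Savin [\ref{bib:MS}] gave an example in the lowest possible dimensions $n=3,$ $m=2.$ All of these minimizers are homogeneous of degree one, and hence Lipschitz.

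The Lipschitz bound is the first step of the scalar theory, and it is a separate question when this step fails. In [\ref{bib:SY2}], \v{S}ver\'ak and Yan constructed non-Lipschitz minimizers for $(n,m)=(3,5)$ and $(n,m)=(4,3),$ and unbounded ones for $(n,m)=(5,14).$ In their examples $\nabla F$ agrees, on the range of $\nabla u,$ with the gradient of a quadratic null-Lagrangian that is invariant under a large group, and this dictates the number of components. For linear equations with measurable coefficients two real components are known to be enough for unboundedness, by the complex valued examples of Maz'ya, Nazarov and Plamenevskii [\ref{bib:MNP}] and Frehse [\ref{bib:Fre}], see also Mooney [\ref{bib:Moo}] for the parabolic case. These examples do not produce an integrand depending on the gradient alone. To our knowledge it has remained open, in every dimension $n\geq3,$ whether minimizers with two components are Lipschitz, and even whether they are bounded. Here we answer both questions in the negative.

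As in [\ref{bib:SY1},\ref{bib:SY2},\ref{bib:MS}], we choose the map first and the integrand afterwards. We look for a homogeneous map $u$ together with a divergence-free field $\sigma,$ which is to become $\nabla F(\nabla u).$ In section~\ref{sec:criterion} we show that $F$ exists as soon as these two fields satisfy one inequality between pairs of points of the unit sphere. With enough symmetry the fields are determined by functions of a single variable, and the first order part of the inequality becomes an ordinary differential equation. In section~\ref{sec:axial} we consider maps that are invariant under rotations about an axis, and prove our main result:

\begin{Theorem}
\label{th:three}
There is $\varepsilon_0>0$ such that for every $\alpha\in(1-\varepsilon_0,1)$ there exist a regular integrand $F\colon\R^{2\times3}\to\R$ and a map $u\colon\R^3\to\R^2$ with the following properties:
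\begin{itemize}
\item[(i)] $u$ is smooth away from the origin, positively homogeneous of degree $\alpha,$ and invariant under rotations about the $x_3$-axis,
\item[(ii)] $u$ is a minimizer for $F,$
\item[(iii)] $|\nabla u(x)|\geq c|x|^{\alpha-1}$ for some $c>0.$ In particular $u$ is not Lipschitz near the origin, and $\nabla u\notin L^p(B)$ for $p\geq3/(1-\alpha).$
\end{itemize}
\end{Theorem}

Together with the classical results this decides the question of Lipschitz regularity for every pair of dimensions.

\begin{Corollary}
\label{co:dimensions}
All minimizers for all regular integrands on $\R^{m\times n}$ are locally Lipschitz if and only if $n\leq2$ or $m=1.$
\end{Corollary}

In section~\ref{sec:biradial} we turn to maps on $\R^k\times\R^l$ that are invariant under rotations of both factors. Identifying $\R^2$ with $\mathbb C,$ and perturbing the function $\log(|x|^2+(i-1)|y|^2),$ we obtain unbounded minimizers:

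\begin{Theorem}
\label{th:unbounded}
There are $n_0$ and $\varepsilon_1>0$ such that for every $n\geq n_0$ and $\alpha\in(-\varepsilon_1,0),$ some regular integrand $F\colon\R^{2\times n}\to\R$ has a nonzero minimizer that is smooth away from the origin and positively homogeneous of degree $\alpha.$
\end{Theorem}

Both constructions are perturbative, and we do not estimate $\varepsilon_0,$ $\varepsilon_1$ or $n_0.$ The $W^{2,2}$ estimate only forces $\alpha>2-n/2.$ We do not know whether two components allow all such degrees, nor whether one can take $n_0=5.$

\section{Homogeneous fields that come from a regular integrand}
\label{sec:criterion}

In this section we reduce both theorems to an inequality on the unit sphere $S=S^{n-1}.$ A dot stands for the Euclidean inner product of vectors or matrices, and $c,C$ are positive constants that may change from line to line.

We say that a smooth function $f(\theta,\tilde\theta)$ on $S\times S$ \textbf{vanishes doubly} if $f$ and its differential are zero on the diagonal. By Taylor's formula such a function satisfies
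\begin{equation}
\label{taylor}
|f(\theta,\tilde\theta)|\leq C\|f\|_{C^2}|\theta-\tilde\theta|^2.
\end{equation}

\begin{Definition}
\label{def:pair}
Let $X,\sigma\colon S\to\R^{m\times n}$ be smooth maps with $\sigma\cdot X>0.$ Put $N=(\sigma\cdot X)^{1/2}$ and
\begin{equation}
\label{excess}
E(\theta,\tilde\theta)=1-\frac{\sigma(\theta)\cdot X(\tilde\theta)}{N(\theta)N(\tilde\theta)}.
\end{equation}
The pair $(X,\sigma)$ is called \textbf{balanced} if $\sigma\cdot dX=X\cdot d\sigma$ as one-forms on $S.$ It is called \textbf{separated} if $E(\theta,\tilde\theta)\geq c|\theta-\tilde\theta|^2$ on $S\times S$ for some $c>0.$
\end{Definition}

The function $E$ is zero on the diagonal, and its differential in $\tilde\theta$ there is $(X\cdot d\sigma-\sigma\cdot dX)/(2N^2).$ Hence a pair is balanced if and only if $E$ vanishes doubly. In particular every separated pair is balanced.

The next lemma is a homogeneous version of the extension arguments in [\ref{bib:SY2},\ref{bib:MS}]; the construction of a convex body through a given submanifold is also found in Ghomi [\ref{bib:Gho}]. We include the proof.

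\begin{Lemma}
\label{lem:criterion}
Let $n\geq2$ and $0<\beta<n/2.$ Let $u\colon\R^n\setminus\{0\}\to\R^m$ and $\sigma\colon\R^n\setminus\{0\}\to\R^{m\times n}$ be smooth. Assume that $\nabla u$ and $\sigma$ are positively homogeneous of degree $-\beta,$ that the rows of $\sigma$ are divergence-free, and that the restriction of $(\nabla u,\sigma)$ to $S$ is a separated pair. Then $u$ is a minimizer for some regular integrand.
\end{Lemma}

\begin{proof}
On $S$ put $Y=\nabla u/N$ and $Y^*=\sigma/N,$ so that
$$Y^*(\theta)\cdot Y(\theta)=1,\qquad Y^*(\theta)\cdot\big(Y(\tilde\theta)-Y(\theta)\big)\leq-c|\theta-\tilde\theta|^2.$$
Choose $a>0$ so small that $a|Y|^2<1$ and $a|Y(\tilde\theta)-Y(\theta)|^2\leq\frac c2|\theta-\tilde\theta|^2,$ and define for $\xi\in\R^{m\times n}$
$$\Phi_0(\xi)=\max_{\theta\in S}\Big[Y^*(\theta)\cdot(\xi-Y(\theta))+a|\xi-Y(\theta)|^2\Big].$$
Then $\Phi_0-a|\xi|^2$ is convex and $\Phi_0(0)<0.$ If $\xi=Y(\tilde\theta),$ the bracket is at most $-\frac c2|\theta-\tilde\theta|^2$ and is zero at $\theta=\tilde\theta,$ so its maximum point is unique and nondegenerate. By compactness and the implicit function theorem, $\Phi_0$ is smooth in a neighborhood $U$ of $Y(S),$ and
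$$\Phi_0(Y(\theta))=0,\qquad\nabla\Phi_0(Y(\theta))=Y^*(\theta).$$

Take $\chi\in C_c^\infty(U)$ equal to $1$ near $Y(S),$ let $\Phi_1$ be a mollification of $\Phi_0,$ and put $\Phi=\chi\Phi_0+(1-\chi)\Phi_1.$ We have $D^2\Phi_1\geq2aI,$ and $\chi(\Phi_0-\Phi_1)$ tends to zero in $C^2$ with the radius of mollification. For a small radius, therefore, $D^2\Phi\geq aI$ and $\Phi(0)<0.$ Thus $\{\Phi\leq0\}$ is a compact convex body containing the origin in its interior, whose boundary is smooth, has positive curvature, and passes through $Y(\theta)$ with outer normal in the direction $Y^*(\theta).$

Let $F_0$ be half the square of the Minkowski functional of this body. It is homogeneous of degree two, and away from the origin it is smooth with $cI\leq D^2F_0\leq CI.$ The vector $\nabla F_0(Y)$ is parallel to $Y^*,$ and $\nabla F_0(Y)\cdot Y=2F_0(Y)=1,$ so $\nabla F_0(Y)=Y^*.$ By homogeneity,
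$$\nabla F_0(\nabla u(x))=\sigma(x)\quad\text{for all}\quad x\neq0.$$

It remains to smooth $F_0$ at the origin. Choose $b>0$ such that $2b|\xi|^2\leq F_0(\xi)$ for all $\xi,$ and $F_0(\nabla u)>3b$ on $S.$ Put $F_1=b(1+|\xi|^2),$ let $\vartheta$ be a smooth convex function with $\vartheta(t)=|t|$ for $|t|\geq b/2,$ and set
$$F=\tfrac12\big(F_0+F_1+\vartheta(F_0-F_1)\big).$$
Then $F=F_1$ near the origin and $F=F_0$ where $F_0>3b.$ Away from the origin $D^2F$ is a convex combination of $D^2F_0$ and $D^2F_1,$ plus a smooth positive semi-definite term with compact support. Hence $F$ is a regular integrand.

Since $\beta>0,$ we have $F_0(\nabla u)>3b$ in $B\setminus\{0\},$ and so $\nabla F(\nabla u)=\sigma$ there. Since $\beta<n/2\leq n-1,$ we have $u\in W^{1,2}(B),$ $\sigma\in L^2(B),$ and the integral of $|\sigma|$ over the sphere $|x|=r$ tends to zero with $r.$ Therefore $\Div\sigma=0$ weakly in $B,$ and for $\varphi\in W_0^{1,2}$ convexity gives
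$$\int_B\big(F(\nabla u+\nabla\varphi)-F(\nabla u)\big)\ud x\geq\int_B\sigma\cdot\nabla\varphi\ud x=0.\qedhere$$
\end{proof}

\section{Minimizers with axial symmetry}
\label{sec:axial}

In this section we prove Theorem~\ref{th:three} and Corollary~\ref{co:dimensions}. We write $x=(x',z)\in\R^2\times\R$ and
$$r=|x|,\qquad\rho=|x'|,\qquad t=z/r,\qquad s=z/\rho.$$
Functions of $t$ will also be regarded as functions of $s,$ and as functions on $S=S^2.$

The first component of the minimizer will be close to the linear function $z,$ and close to a harmonic function outside a band around the equator. Inside the band it gives no separation, and this will be supplied by the second component. The latter is built from a function that is homogeneous of degree one and saddle shaped in the band. The use of such a function, whose degeneracy near the poles is made up for by another component, is the idea of Mooney and Savin [\ref{bib:MS}]. We need a version in which the function $D$ below is nonnegative everywhere.

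\begin{Lemma}
\label{lem:band}
There exist a smooth odd function $\zeta(s),$ equal to $1$ for $s\geq2,$ a function $w=rg_2(t)$ with $g_2$ smooth and even on $[-1,1],$ and a smooth function $G$ on $S,$ such that for $T=\Curl\big(\frac12\zeta(s)(-x_2,x_1,0)\big)$ the function
$$D(\theta,\tilde\theta)=G(\tilde\theta)-G(\theta)-T(\theta)\cdot\big(\nabla w(\tilde\theta)-\nabla w(\theta)\big)$$
has the following properties:
\begin{itemize}
\item[(i)] $D\geq0$ on $S\times S,$ and so $D$ vanishes doubly.
\item[(ii)] Let $C_\pm=\{\theta\in S:\pm t\geq1/\sqrt5\}.$ On every compact subset of $S\times S$ that meets neither $C_+\times C_+$ nor $C_-\times C_-,$ one has $D\geq c|\theta-\tilde\theta|^2$ for some $c>0.$
\end{itemize}
\end{Lemma}

\begin{proof}
Choose $\zeta$ smooth, odd and concave on $[0,\infty),$ with $\zeta(s)=s$ for $|s|\leq\frac12$ and $\zeta(s)=1$ for $s\geq2.$ Choose smooth, even, nonnegative functions $k_0$ and $k_1,$ such that $k_0$ is positive exactly on $J=(-\frac12,\frac12),$ $k_1$ is supported in $10\leq|y|\leq11,$ and
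$$\int_0^\infty yk_0(y)\ud y=1,\qquad\int_0^\infty yk_1(y)\ud y=2.$$
Put $k=k_0-k_1$ and
$$h(s)=\frac12\int_\R|s-y|k(y)\ud y,\qquad w=\rho h(s),\qquad G=\int_0^s\zeta(y)k(y)\ud y.$$
For $|s|\geq11$ the function $w$ is a multiple of $|z|,$ and $G$ and $T$ are locally constant. So all three are smooth at the poles, and in evaluating $D$ a pole may be replaced by a nearby point. Since $h''=k,$ we have
$$q(s):=h(s)-sh'(s)=\int_{|s|}^\infty yk(y)\ud y.$$
Thus $q\leq0$ everywhere and $q\leq-1$ on $J.$ Off the axis,
$$\nabla w=\Big(q\frac{x'}\rho,\ h'\Big),\qquad T=\Big(-\frac{\zeta'}2\frac{x'}\rho,\ \zeta-\frac{s\zeta'}2\Big).$$
Let $\omega\in[0,\pi]$ be the angle between the horizontal parts of $\theta$ and $\tilde\theta.$ Using $q'=-sk$ we get
\begin{equation}
\label{D.formula}
D(\theta,\tilde\theta)=\int_s^{\tilde s}k(y)K(s,y)\ud y-\frac12\zeta'(s)q(\tilde s)(1-\cos\omega),
\end{equation}
where
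$$K(s,y)=\zeta(y)-\zeta(s)-\tfrac12(y-s)\zeta'(s).$$
The last term of (\ref{D.formula}) is nonnegative. The integral does not change when $(s,\tilde s)$ is replaced by $(-s,-\tilde s),$ so we may assume $s\leq\tilde s,$ and we only need $K(s,y)$ for $y>s.$

If $y\leq-10,$ then $K(s,y)=0.$ If $y\in J,$ then $\zeta'\geq\zeta'(s)$ on $[s,y],$ because $\zeta'$ is a nonincreasing function of the absolute value of its argument and is constant on $J.$ Hence
\begin{equation}
\label{K.positive}
K(s,y)\geq\tfrac12\big(\zeta(y)-\zeta(s)\big)>0\quad\text{for}\quad y\in J,\ y>s.
\end{equation}
The range $y\geq10$ occurs only if $\tilde s\geq10,$ and then we consider two cases.

\noindent\textbf{Case 1.} $s\geq0.$ If $s\geq2,$ then $K(s,y)=0.$ If $0\leq s<2,$ concavity gives $1-\zeta(s)\leq(2-s)\zeta'(s)\leq\frac12(y-s)\zeta'(s).$ In either event $K(s,y)\leq0$ and $k(y)\leq0$ for $y\geq10,$ so this range contributes a nonnegative amount.

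\noindent\textbf{Case 2.} $s<0.$ Now the interval of integration contains $(0,\frac12),$ where $K(s,y)\geq y/2$ by (\ref{K.positive}). Since $K(s,y)\leq2$ and $\int_0^\infty k_1\leq\frac15,$ the integral in (\ref{D.formula}) is at least $\frac12-\frac25>0.$

We have shown that the integral is nonnegative, and that it is positive whenever $(s,\tilde s)$ meets $J.$ This proves (i). If $s=\tilde s\in J$ and $\omega\neq0,$ the last term of (\ref{D.formula}) is positive. As $C_\pm=\{\pm s\geq\frac12\},$ it follows that $D>0$ for every pair of distinct points that do not lie in the same cap. Finally, for $s,\tilde s\in J$ we have
$$D\geq\frac12\int_s^{\tilde s}k_0(y)(y-s)\ud y+\frac12(1-\cos\omega),$$
which is at least $c|\theta-\tilde\theta|^2$ near each point of the diagonal with $s\in J.$ Now (ii) follows by compactness.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{th:three}.} Put $\alpha=1-\varepsilon.$ To smooth functions $g(t)$ and $\psi(t)$ we associate the gradient of $r^\alpha g(t)$ and the divergence-free field
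$$V[\psi]=\Curl\big(r^{-\varepsilon}\psi(t)(-x_2,x_1,0)\big).$$
Both are homogeneous of degree $-\varepsilon.$ On $S$ they equal $(p_1x',p_2)$ and $(P_1x',P_2)$ respectively, where
\begin{equation}
\label{profiles}
\begin{aligned}
p_1&=\alpha g-tg',&\qquad p_2&=tp_1+g',\\
P_1&=\varepsilon t\psi-(1-t^2)\psi',&\qquad P_2&=tP_1+(1+\alpha)\psi.
\end{aligned}
\end{equation}
We seek $u=r^\alpha(g_1(t),g_2(t)),$ with $g_2$ from Lemma~\ref{lem:band}, and $\sigma$ with rows $\sigma_j=V[\psi_j].$ The pair $(\nabla u,\sigma)$ is balanced if
\begin{equation}
\label{balance}
\Lambda(\psi_1,g_1)+\Lambda(\psi_2,g_2)=0,
\end{equation}
where
$$\Lambda(\psi,g)=(1-t^2)(P_1p_1'-p_1P_1')+P_2p_2'-p_2P_2'.$$
The expression $\Lambda$ is bilinear and of second order in $g,$ and by (\ref{profiles}) the coefficient of $g''$ is $(1+\alpha)(1-t^2)\psi.$

Let $L_\alpha(t)={}_2F_1(-\alpha,\alpha+1;1;\frac{1-t}2)$ be the Legendre function. It is smooth in $(\alpha,t)$ for $t\in(-1,1],$ and it solves
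$$\big((1-t^2)L_\alpha'\big)'+\alpha(\alpha+1)L_\alpha=0,\qquad L_\alpha(1)=1.$$
Put $H=r^\alpha L_\alpha(t)$ and $\psi_H=L_\alpha'/(1+\alpha).$ By this equation and (\ref{profiles}),
\begin{equation}
\label{harmonic}
V[\psi_H]=\nabla H,\quad\text{and hence}\quad\Lambda(\psi_H,L_\alpha)=0.
\end{equation}
For $\alpha=1$ we have $L_1=t$ and $\psi_H=\frac12.$ Moreover $\partial_\alpha L_\alpha|_{\alpha=1}=t\log\frac{1+t}2+t-1,$ since this is the solution of $((1-t^2)f')'+2f=-3t$ that is smooth and zero at $t=1.$ Substituting in (\ref{profiles}) gives $\partial_\varepsilon p_1=1/(1+t)$ at $\varepsilon=0.$ Therefore on the upper hemisphere
\begin{equation}
\label{stereo}
\frac{\nabla H}{|\nabla H|}=e_3+\varepsilon\Big(\frac{x'}{1+t},0\Big)+O(\varepsilon^2).
\end{equation}
The rest of the argument is divided into three steps.

\medskip
\noindent\textbf{Step 1.} We construct balanced pairs depending smoothly on two small parameters $\varepsilon$ and $\delta.$

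\noindent\textbf{Proof of Step 1.} Fix a smooth even function $\chi(t)\geq0$ that is supported in $(-\frac14,\frac14)$ and equals $1$ near $0.$ With a third small parameter $\mu,$ define
$$\psi_1=(1-\chi)\psi_H(|t|)+\big(\tfrac12+\mu\big)\chi,\qquad\psi_2=\delta\zeta\psi_1.$$
These functions are smooth on $[-1,1],$ the first is even and positive, and the second is odd. Thus (\ref{balance}) is a nonsingular linear second order equation for $g_1$ on $(-1,1).$ For $s\geq2$ we have $\psi_1=\psi_H$ and $\psi_2=\delta\psi_H,$ and the equation reads $\Lambda(\psi_H,g_1+\delta g_2)=0.$ In view of (\ref{harmonic}), there is a unique solution $g_1$ on $(-1,1]$ with
$$g_1=L_\alpha-\delta g_2\quad\text{for}\quad s\geq2.$$
It is smooth in $(t,\varepsilon,\delta,\mu).$ When the three parameters vanish, $g_1=t$ and $\nabla u_1=\sigma_1=e_3.$

We choose $\mu$ so that $g_1(0)=0.$ Let $\dot u$ be the derivative of $u_1$ in $\mu$ at $\varepsilon=\delta=\mu=0.$ Differentiating the relation $\sigma_1\cdot d\nabla u_1=\nabla u_1\cdot d\sigma_1,$ which is (\ref{balance}) for $\delta=0,$ we find that $\partial_z\dot u-V[\chi]\cdot e_3$ is constant. Both terms vanish near the north pole, so
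$$\partial_z\dot u=V[\chi]\cdot e_3=2\chi-s\frac{d\chi}{ds}.$$
On a vertical line with $\rho=1$ we have $z=s,$ and $\dot u=0$ for $z\geq2.$ Integration along this line gives
$$\partial_\mu g_1(0)=-\int_0^\infty\Big(2\chi-s\frac{d\chi}{ds}\Big)\ud s=-3\int_0^\infty\chi\ud s\neq0.$$
By the implicit function theorem there is a smooth function $\mu(\varepsilon,\delta),$ with $\mu(0,0)=0,$ for which $g_1(0)=0.$

Since $\psi_2$ is odd and $g_2$ is even, $\Lambda(\psi_2,g_2)$ is odd. Since $\psi_1$ is even, replacing $g(t)$ by $-g(-t)$ turns $\Lambda(\psi_1,g)(t)$ into $-\Lambda(\psi_1,g)(-t).$ Hence $-g_1(-t)$ also solves (\ref{balance}), and it has the same Cauchy data at $0$ as $g_1.$ So $g_1$ is odd, and it is smooth on all of $[-1,1],$ jointly with $(\varepsilon,\delta).$ As $\sigma\cdot\nabla u=1$ for $\varepsilon=\delta=0,$ this product is positive on $S$ for small parameters, which completes the step.

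\medskip
\noindent\textbf{Step 2.} The function (\ref{excess}) of these pairs has in $C^2(S\times S)$ the expansion
\begin{equation}
\label{expansion}
E=\delta D+\varepsilon^2E_2+O(|\varepsilon\delta|+\delta^2+|\varepsilon|^3).
\end{equation}
Here $E_2$ and the remainder vanish doubly, and $E_2\geq c|\theta-\tilde\theta|^2$ on $U_+\times U_+$ and on $U_-\times U_-,$ where $U_\pm=\{\theta\in S:\pm t>\frac14\}.$

\noindent\textbf{Proof of Step 2.} By Step 1, $E$ vanishes doubly for all small $(\varepsilon,\delta),$ and therefore so do its derivatives in the parameters. At $\varepsilon=\delta=0$ we have
$$\nabla u_1=\sigma_1=e_3,\qquad\nabla u_2=\nabla w,\qquad\sigma_2=0,\qquad N=1,\qquad E=0.$$
Let a dot denote the derivative at this point in a direction $(\dot\varepsilon,\dot\delta).$ Then $\dot\sigma_2=\dot\delta\,T,$ and
$$\dot E=\dot N(\theta)+\dot N(\tilde\theta)-\dot\sigma_1(\theta)\cdot e_3-e_3\cdot\nabla\dot u_1(\tilde\theta)-\dot\delta\,T(\theta)\cdot\nabla w(\tilde\theta).$$
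Thus $\dot E-\dot\delta D$ has the form $f_1(\theta)+f_2(\tilde\theta).$ It vanishes doubly, so $f_1$ and $f_2$ are constants with sum zero. Hence $\dot E=\dot\delta D,$ and Taylor's formula gives (\ref{expansion}) with $E_2=\frac12\partial_\varepsilon^2E|_{\varepsilon=\delta=0}.$

To find $E_2,$ take $\delta=0.$ Then $\sigma_2=0,$ and on $U_+$ we have $\psi_1=\psi_H.$ By (\ref{harmonic}) and uniqueness, $g_1=L_\alpha$ there, so that $\sigma_1=\nabla u_1=\nabla H.$ Consequently on $U_+\times U_+$ the function $E$ is half the squared distance between the two values of $\nabla H/|\nabla H|.$ By (\ref{stereo}),
$$E_2=\frac12\Big|\frac{x'}{1+t}-\frac{\tilde x'}{1+\tilde t}\Big|^2\geq c|\theta-\tilde\theta|^2,$$
because the inverse of the stereographic projection is Lipschitz. By the parity of $g_j$ and $\psi_j,$ the function $E$ is unchanged when both points are reflected in the equator, and this gives the bound on $U_-\times U_-.$

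\medskip
\noindent\textbf{Step 3.} There is $M>0$ such that the pair with $\delta=M\varepsilon^2$ is separated for all small $\varepsilon>0.$

\noindent\textbf{Proof of Step 3.} Let $\mathcal K$ be the complement in $S\times S$ of $(U_+\times U_+)\cup(U_-\times U_-).$ It is compact and $C_\pm\subset U_\pm,$ so $D\geq c|\theta-\tilde\theta|^2$ on $\mathcal K$ by Lemma~\ref{lem:band}(ii). Also $|E_2|\leq C|\theta-\tilde\theta|^2$ by (\ref{taylor}). Hence for a large $M$ the inequality
$$MD+E_2\geq c|\theta-\tilde\theta|^2$$
holds on $\mathcal K.$ Off $\mathcal K$ it holds by Step 2, since $D\geq0.$ With this $M$ fixed, (\ref{expansion}) and (\ref{taylor}) give
$$E\geq(c\varepsilon^2-C\varepsilon^3)|\theta-\tilde\theta|^2,$$
as required.

\medskip
Lemma~\ref{lem:criterion} with $\beta=\varepsilon$ now gives (ii). Property (i) holds by construction. Finally $\nabla u\neq0$ on $S,$ since $\sigma\cdot\nabla u>0,$ and (iii) follows by homogeneity.\qed

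\medskip
\noindent\textbf{Proof of Corollary~\ref{co:dimensions}.} If $n\leq2$ or $m=1,$ minimizers are smooth [\ref{bib:DeG1},\ref{bib:Nash},\ref{bib:Mor}]. Let $n\geq3$ and $m\geq2,$ and take $F$ and $u$ from Theorem~\ref{th:three}. Apply $F$ to the upper left $2\times3$ block of an $m\times n$ matrix, and add the sum of the squares of the other entries. This defines a regular integrand. The map $(u(x_1,x_2,x_3),0,\dots,0)$ is a weak solution of its Euler--Lagrange system in $B,$ hence a minimizer, and it is not locally Lipschitz.\qed

\section{Minimizers with two rotational symmetries}
\label{sec:biradial}

Now we prove Theorem~\ref{th:unbounded}. We identify $\R^2$ with $\mathbb C,$ so that $a\cdot b=\mathrm{Re}(\bar ab),$ and $2\times n$ matrices become vectors in $\mathbb C^n.$ For $(x,y)\in\R^k\times\R^l$ put
$$r^2=|x|^2+|y|^2,\qquad\tau=|y|^2/r^2.$$
Given a small real number $\gamma$ and smooth functions $g,\psi\colon[0,1]\to\mathbb C,$ set $\nu=1-\gamma,$ $\Psi=r^{-2\nu}\psi(\tau)$ and
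\begin{equation}
\label{ansatz}
u=\frac{r^{2\gamma}-1}{2\gamma}+\frac12r^{2\gamma}g(\tau),\qquad
\sigma=\frac1l\Big(x\Div_y(y\Psi),\ -y\Div_x(x\Psi)\Big),
\end{equation}
where the first term of $u$ is $\log r$ if $\gamma=0.$ The field $\sigma$ is divergence-free, because the operators $k+x\cdot\nabla_x$ and $l+y\cdot\nabla_y$ commute. Both $\nabla u$ and $\sigma$ are homogeneous of degree $2\gamma-1.$ With $\kappa=k/l$ and $h=1/l,$ their restrictions to the unit sphere are
\begin{equation}
\label{pair}
X=(p_1x,\ p_2y),\qquad\sigma=(P_1x,\ P_2y),
\end{equation}
where now
\begin{equation}
\label{profiles2}
\begin{aligned}
p_1&=1+\gamma g-\tau g',&\qquad P_1&=\psi+2h\tau\big((1-\tau)\psi'-\nu\psi\big),\\
p_2&=1+\gamma g+(1-\tau)g',&\qquad P_2&=-\kappa\psi+2h(1-\tau)\big(\tau\psi'+\nu\psi\big).
\end{aligned}
\end{equation}

If $k,l\geq2,$ any two points of the sphere can be brought into $\R^2\times\R^2$ by an element of $O(k)\times O(l),$ which changes neither $E$ nor their distance. It is therefore enough to verify separation for the pair defined by (\ref{pair}) and (\ref{profiles2}) on the fixed sphere $S^3\subset\R^2\times\R^2.$ There we may treat $\kappa$ and $h$ as free real parameters. The value $h=0$ corresponds to infinitely many variables. The lowering of the order of a radial operator in this limit is familiar from the derivation of parabolic equations from elliptic ones, see [\ref{bib:Dav}]. We start with this limiting case, using a profile that turns in the complex plane as in the linear examples of [\ref{bib:Fre},\ref{bib:Moo}].

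Put $\lambda=i-1$ and
$$Q=1-\tau+\lambda\tau=|Q|e^{i\phi},\qquad g_0=\log Q.$$
Then $|Q|^2\geq\frac15$ and $\phi'=|Q|^{-2},$ so $\phi$ increases from $0$ to $3\pi/4$ and $0<\phi'\leq5.$ For $\kappa>0$ put
\begin{equation}
\label{psi}
\eta=\Big(\frac{\kappa\tau}{1-\tau+\kappa\tau}\Big)^{1/2},\qquad\Theta(\tau)=\int_0^\tau\eta^2\phi'\ud\tau,\qquad\psi=\frac{e^{-2\Theta}}Q.
\end{equation}
The function $\psi$ is smooth on $[0,1].$ Since $\mathrm{Im}(\psi'/\psi)=-\phi'\neq0,$ the vectors $\psi$ and $\psi'$ are linearly independent over $\R$ at every point of this interval.

\begin{Lemma}
\label{lem:limit}
If $\kappa>0$ is small enough, then the pair (\ref{pair}) with $\gamma=h=0,$ $g=g_0$ and $\psi$ as in (\ref{psi}) is separated on $S^3.$
\end{Lemma}

\begin{proof}
Here $X=(x,\lambda y)/Q$ and $\sigma=\psi\,(x,-\kappa y).$ Put
$$R=(|x|^2+\kappa|y|^2)^{1/2},\qquad v=(v_1,v_2)=\frac{(x,\sqrt\kappa\,y)}R.$$
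The map $\theta\mapsto v$ is a diffeomorphism of $S^3,$ and $|v_2|=\eta.$ We mark values at $\tilde\theta$ with a tilde and write $\Delta=\tilde\phi-\phi.$ Since $\mathrm{Re}(-\lambda e^{-i\Delta})=\cos\Delta-\sin\Delta,$ we have
$$\sigma\cdot\tilde X=\frac{e^{-2\Theta}R\tilde R}{|Q||\tilde Q|}\big(v\cdot\tilde v\cos\Delta-v_2\cdot\tilde v_2\sin\Delta\big).$$
In particular $\sigma\cdot X>0$ and $N=e^{-\Theta}R/|Q|.$ Using $e^{\Theta-\tilde\Theta}\geq1+\Theta-\tilde\Theta$ we obtain
\begin{equation}
\label{E.limit}
e^{\Theta-\tilde\Theta}E\geq1-v\cdot\tilde v\cos\Delta-A,\qquad A:=\tilde\Theta-\Theta-v_2\cdot\tilde v_2\sin\Delta.
\end{equation}
Put $d=(|v-\tilde v|^2+\Delta^2)^{1/2}.$ The quantity $1-v\cdot\tilde v\cos\Delta$ is at least $1-|\cos\Delta|,$ and also at least $\frac12(1-v\cdot\tilde v)(1+\cos\Delta).$ Since $|\Delta|\leq3\pi/4,$ there is a constant $c_0>0,$ independent of $\kappa,$ with
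\begin{equation}
\label{main.term}
1-v\cdot\tilde v\cos\Delta\geq c_0d^2.
\end{equation}

Next we estimate $|A|.$ Interchanging the two points changes only the sign of $A,$ so we may assume $\Delta\geq0.$ Regard $\eta$ as an increasing function of the angle, denote its values at $\phi$ and $\tilde\phi$ by $\eta_0$ and $\eta_1,$ and put
$$I=\int_\phi^{\tilde\phi}\eta\ud\phi\geq\eta_0\Delta.$$
Note that $0\leq\eta_1-\eta_0\leq d.$ We split $A$ as
$$A=\int_\phi^{\tilde\phi}(\eta^2-\eta_0\eta_1)\ud\phi+(\eta_0\eta_1-v_2\cdot\tilde v_2)\Delta+v_2\cdot\tilde v_2(\Delta-\sin\Delta).$$
For $\eta_0\leq\eta\leq\eta_1$ one has $|\eta^2-\eta_0\eta_1|\leq\eta(\eta_1-\eta_0),$ so the first term is at most $Id$ in absolute value. Since
$$0\leq\eta_0\eta_1-v_2\cdot\tilde v_2=\eta_0(\eta_1-\eta_0)+v_2\cdot(v_2-\tilde v_2)\leq2\eta_0d,$$
the second term is at most $2Id.$ The third is at most $\eta_0\Delta^3/6\leq Id$ in absolute value. Thus $|A|\leq4Id.$

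Finally, $\tau=\eta^2/(\eta^2+\kappa(1-\eta^2)),$ which gives $d\tau/d\eta\leq2\kappa\eta^{-3}.$ Where $\eta\geq\kappa^{1/3}$ we therefore have $\eta\,d\phi/d\eta\leq10\kappa\eta^{-2}\leq10\kappa^{1/3}.$ Splitting the integral $I$ at $\eta=\kappa^{1/3}$ we get
$$I\leq\kappa^{1/3}\big(\Delta+10(\eta_1-\eta_0)\big)\leq11\kappa^{1/3}d.$$
Hence $|A|\leq44\kappa^{1/3}d^2.$ If $44\kappa^{1/3}<c_0,$ then (\ref{E.limit}) and (\ref{main.term}) give $E\geq c|v-\tilde v|^2,$ and so the pair is separated.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{th:unbounded}.} Fix a value $\kappa_0$ for which Lemma~\ref{lem:limit} holds, and keep the corresponding function $\psi$ fixed from now on. We let the parameters $(\gamma,h,\kappa)$ in (\ref{profiles2}) vary near $(0,0,\kappa_0).$

\medskip
\noindent\textbf{Step 1.} There is a function $g,$ smooth in $(\tau,\gamma,h,\kappa)$ and equal to $g_0$ at $(0,0,\kappa_0),$ for which the pair (\ref{pair}) is balanced.

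\noindent\textbf{Proof of Step 1.} We have $\sigma\cdot dX-X\cdot d\sigma=\mathcal L(g)\,d\tau,$ where
$$\mathcal L(g)=(1-\tau)(P_1\cdot p_1'-p_1\cdot P_1')+\tau(P_2\cdot p_2'-p_2\cdot P_2').$$
At $(0,0,\kappa_0)$ we have $\mathcal L(g_0)=0,$ because a separated pair is balanced. Put $a=1+\kappa-2h\nu$ and $b=1-\tau-\kappa\tau.$ By (\ref{profiles2}),
$$P_1-P_2=a\psi,\qquad(1-\tau)P_1+\tau P_2=b\psi+2h\tau(1-\tau)\psi'.$$
Write $g=g_0+f.$ This adds $\gamma f-\tau f'$ to $p_1$ and $\gamma f+(1-\tau)f'$ to $p_2.$ With the notation
$$j_0=\psi\cdot f',\qquad j_1=\psi'\cdot f',\qquad W=\mathcal L(g_0)-\gamma\big((1-\tau)P_1'+\tau P_2'\big)\cdot f,$$
we obtain
\begin{align}
\mathcal L(g_0+f)&=W-\nu\big((1-\tau)P_1+\tau P_2\big)\cdot f'-a\tau(1-\tau)(\psi\cdot f''-\psi'\cdot f')\nonumber\\
&=W-\nu bj_0+\tau(1-\tau)\big(2(a-\nu h)j_1-aj_0'\big).
\label{L.formula}
\end{align}
The function $q=1-\tau-\tau/\kappa$ satisfies $1-bq=(2+\kappa+\kappa^{-1})\tau(1-\tau).$ Therefore (\ref{L.formula}) vanishes if
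\begin{equation}
\label{system}
\nu j_0=qW,\qquad2(a-\nu h)j_1=\frac a\nu(qW)'-(2+\kappa+\kappa^{-1})W.
\end{equation}
This is a linear first order system for $f\colon[0,1]\to\R^2$ with smooth coefficients. On the right hand sides $f'$ occurs only with the factor $\gamma.$ Since $\psi$ and $\psi'$ are linearly independent, the system can be solved for $f'$ on the closed interval $[0,1]$ when the parameters are close to $(0,0,\kappa_0).$ Its solution with $f(0)=0$ is smooth in all variables. At $(0,0,\kappa_0)$ we have $W=0,$ and so $f=0.$ By continuity $\sigma\cdot X>0$ for nearby parameters.

\medskip
\noindent\textbf{Step 2.} The pairs of Step 1 are separated for all parameters close to $(0,0,\kappa_0).$

\noindent\textbf{Proof of Step 2.} Let $E_0$ be the function (\ref{excess}) at $(0,0,\kappa_0).$ The difference $E-E_0$ vanishes doubly, and it tends to zero in $C^2(S^3\times S^3)$ as the parameters tend to $(0,0,\kappa_0).$ The claim follows from (\ref{taylor}) and Lemma~\ref{lem:limit}.

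\medskip
For large $n$ write $n=k+l,$ where $l$ is the integer part of $n/(1+\kappa_0).$ Then $k,l\geq2,$ and $(1/l,k/l)\to(0,\kappa_0)$ as $n\to\infty.$ Hence there are $n_0$ and $\varepsilon_1$ such that Step 2 applies with $h=1/l,$ $\kappa=k/l$ and $\gamma=\alpha/2,$ whenever $n\geq n_0$ and $-\varepsilon_1<\alpha<0.$ We may also assume $1+\varepsilon_1<n_0/2.$ By Lemma~\ref{lem:criterion} with $\beta=1-\alpha,$ the map $u$ in (\ref{ansatz}) is a minimizer for a regular integrand. So is
$$u+\frac1\alpha=r^\alpha\Big(\frac1\alpha+\frac12g(\tau)\Big).$$
This map is homogeneous of degree $\alpha,$ and it is nonzero because $\sigma\cdot\nabla u>0.$\qed

\section*{References}
\begin{enumerate}
\item\label{bib:Cam} S. Campanato. H\"older continuity of the solutions of some non-linear elliptic systems. \textit{Adv. in Math.} 48 (1983), 16--43.
\item\label{bib:Dav} B. Davey. Parabolic theory as a high-dimensional limit of elliptic theory. \textit{Arch. Ration. Mech. Anal.} 228 (2018), 159--196.
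\item\label{bib:DeG1} E. De Giorgi. Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari. \textit{Mem. Accad. Sci. Torino Cl. Sci. Fis. Mat. Nat.} (3) 3 (1957), 25--43.
\item\label{bib:DeG2} E. De Giorgi. Un esempio di estremali discontinue per un problema variazionale di tipo ellittico. \textit{Boll. Un. Mat. Ital.} (4) 1 (1968), 135--137.
\item\label{bib:Fre} J. Frehse. An irregular complex valued solution to a scalar uniformly elliptic equation. \textit{Calc. Var. Partial Differential Equations} 33 (2008), 263--266.
\item\label{bib:Gho} M. Ghomi. Strictly convex submanifolds and hypersurfaces of positive curvature. \textit{J. Differential Geom.} 57 (2001), 239--271.
\item\label{bib:HLN} W. Hao, S. Leonardi and J. Ne\v{c}as. An example of irregular solution to a nonlinear Euler--Lagrange elliptic system with real analytic coefficients. \textit{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 23 (1996), 57--67.
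\item\label{bib:MNP} V. G. Maz'ya, S. A. Nazarov and B. A. Plamenevskii. Absence of a De Giorgi-type theorem for strongly elliptic equations with complex coefficients. \textit{Zap. Nauchn. Sem. LOMI} 115 (1982), 156--168.
\item\label{bib:Moo} C. Mooney. Singularities of complex-valued solutions to linear parabolic equations. \textit{Int. Math. Res. Not.} (2021).
\item\label{bib:MS} C. Mooney and O. Savin. Some singular minimizers in low dimensions in the calculus of variations. \textit{Arch. Ration. Mech. Anal.} 221 (2016), 1--22.
\item\label{bib:Mor} C. B. Morrey. \textit{Multiple Integrals in the Calculus of Variations.} Springer, 1966.
\item\label{bib:Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \textit{Amer. J. Math.} 80 (1958), 931--954.
\item\label{bib:Nec} J. Ne\v{c}as. Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity. In \textit{Theory of Nonlinear Operators,} Akademie-Verlag, Berlin, 1977, 197--206.
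\item\label{bib:SY1} V. \v{S}ver\'ak and X. Yan. A singular minimizer of a smooth strongly convex functional in three dimensions. \textit{Calc. Var. Partial Differential Equations} 10 (2000), 213--221.
\item\label{bib:SY2} V. \v{S}ver\'ak and X. Yan. Non-Lipschitz minimizers of smooth uniformly convex functionals. \textit{Proc. Natl. Acad. Sci. USA} 99 (2002), 15269--15276.
\end{enumerate}

\end{document}
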